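# The Lebeau–Robbiano inequality for elliptic operators of any order with general self-adjoint boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lebeau–Robbiano spectral inequality, with the optimal exponent and from any set of positive measure, for two classes of operators. The first consists of the polyharmonic operators $(-\Delta_g)^m$ of a Lipschitz metric on a $C^{1,\mathrm{Dini}}$ domain. The second consists of elliptic systems of any order with analytic coefficients on a $C^{1,\alpha}$ domain. The boundary conditions need only be self-adjoint and satisfy a weak coercivity condition. This solves a problem of Zongo and Robbiano and proves a conjecture of Le Rousseau and Robbiano. Null controllability of the parabolic equations follows.

## 1. Introduction

Let $A$ be a self-adjoint realisation in $L^2(\Omega)$ of an elliptic operator of order $q$, and put
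$$E_\mu=\operatorname{Ran}\mathbf 1_{[-\mu^q,\mu^q]}(A),\qquad \mu\ge1 .$$
The *spectral inequality* from a set $\omega\subset\Omega$ is
$$\|f\|_{L^2(\Omega)}\le e^{C\mu}\|f\|_{L^2(\omega)}\qquad(\mu\ge 1,\ f\in E_\mu).\tag{SI}$$
The exponent is optimal already for the Dirichlet Laplacian [JL].

### Previous results

For the Dirichlet Laplacian on a smooth domain and open $\omega$, (SI) is due to Lebeau–Robbiano, Lebeau–Zuazua and Jerison–Lebeau [LR, LZ, JL]. It was extended to measurable $\omega$ and locally star-shaped Lipschitz domains in [AEWZ]. Burq and Moyano [BM] treat measurable $\omega$, Lipschitz metrics and $C^{1,1}$ boundaries, under Dirichlet or Neumann conditions. Mixed conditions with a smooth interface are considered in [CR].

For higher-order boundary problems, the best results I know are these.

- Apraiz–Escauriaza [AE] and Escauriaza–Montaner–Zhang [EMZ] obtain observability from measurable sets when both the coefficients and the boundary are analytic.
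- Le Rousseau and Robbiano [LRR] prove (SI) for the clamped bi-Laplacian, with smooth metric and boundary and open $\omega$. They conjecture in their introduction that $W^{1,\infty}$ coefficients suffice.
- Zongo and Robbiano [ZR] treat $\Delta^2$ under Lopatinskiĭ–Šapiro conditions, assuming in addition that these conditions hold for $D_s^4+\Delta^2$. They pose the case of $(-\Delta)^m$, $m\ge3$, as an open problem [ZR, §1.4].

### Results

Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. Apart from self-adjointness, our only assumption on the boundary conditions is that for some $\delta,C_0>0$,
$$\|f\|_{L^2(\Omega)}\le C_0\|f\|_{L^2(\{d>\delta/\mu\})}\qquad(\mu\ge1,\ f\in E_\mu).\tag{H}$$
By Lemma 4, (H) holds if $D(A)\subset H^q(\Omega)$, or if the form domain lies in $H^{q/2}(\Omega)$. This covers all self-adjoint Lopatinskiĭ–Šapiro problems. It also covers all coercive symmetric variational problems, including nonlocal conditions and mixed conditions with an arbitrary interface. Some assumption is needed, since the kernel of the Krein Laplacian contains all harmonic functions in $L^2$.

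For the first theorem, let $M$ be a smooth $n$-manifold with a locally Lipschitz Riemannian metric and Laplacian $\Delta$. Let $\Omega=\{\rho_0>0\}\Subset M$ be connected, where $\rho_0\in C^1$ and $\nabla\rho_0\neq0$ on $\partial\Omega\ne\emptyset$. Let $\varpi\not\equiv0$ be a concave modulus of continuity for the first derivatives of $\rho_0$ in a fixed finite atlas near $\overline\Omega$. Put
$$I(\mu)=\int_{1/\mu}^1\varpi(r)\,\frac{dr}r .$$
We call $A$ a *realisation of $(-\Delta)^m$* if every $f\in D(A)$ satisfies $f,\Delta f,\dots,\Delta^{m-1}f\in H^2_{\rm loc}(\Omega)$ and $Af=(-\Delta)^mf$.

**Theorem 1.** *Let $m\ge1$ and $q=2m$. Let $A$ be a self-adjoint realisation of $(-\Delta)^m$ satisfying (H), and let $\omega\subset\Omega$ have positive measure. Then*
$$\|f\|_{L^2(\Omega)}\le \exp\big(C\mu\,e^{CI(\mu)}\big)\|f\|_{L^2(\omega)}\qquad(\mu\ge1,\ f\in E_\mu).$$
*In particular, (SI) holds if $\partial\Omega$ is $C^{1,\mathrm{Dini}}$, that is, if $I$ is bounded. On every $C^1$ domain the exponent is $\mu^{1+o(1)}$.*

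**Theorem 2.** *Let $\Omega\subset\mathbb R^n$ be a bounded connected $C^{1,\alpha}$ domain, $0<\alpha\le1$. Let $P(x,D)$ be an $N\times N$ system of order $q\ge1$ with coefficients real-analytic near $\overline\Omega$. Assume that its principal symbol is Hermitian and invertible for $x\in\overline\Omega$, $\xi\neq0$. Let $A$ be self-adjoint in $L^2(\Omega;\mathbb C^N)$, act as $P$ in the sense of distributions, and satisfy (H). Then (SI) holds for every $\omega\subset\Omega$ of positive measure.*

**Corollary 3.** *In either theorem, let $q\ge2$ and let $A$ be bounded below. Then $\partial_ty+Ay=\mathbf 1_\omega h$ is null controllable in $L^2$ in every time $T>0$. When (SI) holds, the cost is at most $\exp(CT^{-1/(q-1)})$ for $T\le1$.*

Theorem 1 solves the problem of [ZR] for every $m$, and removes their additional assumption when $m=2$.

It also proves the conjecture of [LRR]. For a Lipschitz metric, the clamped bi-Laplacian is the operator of the form $\int|\Delta f|^2$ on $H_0^2(\Omega)$. This form is closed by the $H^2$ estimate for Lipschitz coefficients. For $f\in D(A)$, the function $\Delta f\in L^2$ solves $\Delta(\Delta f)=Af$ by transposition, so it lies in $H^2_{\rm loc}$ by the same estimate and duality. Thus Theorem 1 applies.

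Theorem 2 removes analyticity of the boundary and of the boundary conditions from the self-adjoint analytic theory. It applies, for example, to anisotropic elasticity and anisotropic plates with clamped, free or mixed conditions. It is false for general smooth coefficients, because a smooth elliptic operator $P$, and hence $P^*P$, can have a compactly supported null function [Pl].

### Method

The starting point is the work of Egidi, Mugnolo and Seelmann on quantum graphs [EMS], which builds on Kovrijkine [K]. There the vertex conditions enter only through a Bernstein inequality given by the spectral theorem. A "bad" part carrying at most half of the mass is discarded, and the remaining argument never sees a vertex.

We take the bad part to be the boundary layer $\{d\le\delta/\mu\}$, and we use the Bernstein inequality $\|A^jf\|\le\mu^{qj}\|f\|$. The new task is to propagate smallness to within one wavelength of the boundary, using no boundary condition and losing no power of $\mu$. Lemmas 6 and 8 make this possible.

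Propagation up to the boundary without boundary conditions appears in logarithmic stability estimates for the Cauchy problem [Ph, B]. We also use three classical devices: convexified Carleman weights, the Gaussian windows of analytic microlocal analysis, and a spectral gap argument in the style of Agmon and Nirenberg.

## 2. Preliminaries

We write $D=-i\partial$, and $\|\cdot\|$ is the $L^2$ norm. The constants $c,C>0$ and $\theta\in(0,1)$ may change from line to line. They never depend on $\mu$, $\tau$ or $f$.

**Lemma 4.** *If $D(|A|^{s/q})\subset H^s(\Omega)$ for some $s>0$, then (H) holds.*

*Proof.* The closed graph theorem gives $\|f\|_{H^s}\le C\mu^s\|f\|$ on $E_\mu$. By interpolation we may assume $s<1/2$. Hardy's inequality $\|d^{-s}f\|\le C\|f\|_{H^s}$ [G, §1.4.4] gives $\|f\|_{L^2(d\le\delta/\mu)}\le C\delta^s\|f\|$. Take $\delta$ small. ∎

Besides interior elliptic regularity, we use three known results.

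**(LM)** [LM, Theorem 5.1]. Let $u$ be a real solution of $\operatorname{div}(a\nabla u)=0$ in a domain $O\subset\mathbb R^n_x\times\mathbb R_t$, with $a$ symmetric, Lipschitz and uniformly elliptic. Let $\mathcal K\subset O$ be compact, and let $E\subset\mathcal K\cap\{t=0\}$ have $n$-dimensional measure at least $e_0>0$. Then
$$\sup_{\mathcal K}|\nabla u|\le C\big(\sup_E|\nabla u|\big)^\theta\big(\sup_O|\nabla u|\big)^{1-\theta},$$
where $C,\theta$ depend only on $a,O,\mathcal K,e_0$.

**(V)** ([V], combined with the two-constants theorem). Let $O\subset\mathbb C^k$ be open and connected, let $\mathcal K\subset O$ be compact, and let $E\subset O\cap\mathbb R^k$ have positive measure. Then all bounded holomorphic $G$ on $O$ satisfy
$$\sup_{\mathcal K}|G|\le C\|G\|_{L^2(E)}^\theta\big(\sup_O|G|\big)^{1-\theta}.$$

**(M)** [M]. Let $A\ge0$ and $0<a<1$. Suppose $\|f\|\le Ce^{C\lambda^a}\|f\|_{L^2(\omega)}$ on $\operatorname{Ran}\mathbf 1_{[0,\lambda]}(A)$ for all $\lambda$. Then $\partial_ty+Ay=\mathbf 1_\omega h$ is null controllable in every time $T\le1$, with cost at most $\exp(CT^{-a/(1-a)})$.

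Corollary 3 follows from the theorems and (M), after adding a constant to $A$. Take $a=1/q$, or any $a\in(1/q,1)$ in the $C^1$ case.

In both proofs below, $f\in E_\mu$, $\|f\|=1$ and $\eta=\|f\|_{L^2(\omega)}$.

## 3. Proof of Theorem 1

Fix concentric coordinate balls $B_0\Subset B_1\Subset\dots\Subset B_4\Subset\Omega$ with $|\omega\cap B_0|>0$.

### 3.1. The weight

**Lemma 5.** *There is $\rho\in C^\infty(\Omega)$ with $0<\rho\le1$ and $\rho\asymp d$, such that*
$$|\nabla\rho|\le C,\qquad |\operatorname{Hess}\rho|\le C\varpi(\rho)/\rho\ \text{ a.e.},\qquad |\nabla\rho|\ge c\ \text{ outside }B_0 .$$

*Proof.* In each chart, glue the first-order Taylor polynomials of $\rho_0$ at the centres of Whitney cubes by a Whitney partition of unity. Then glue the charts by a fixed partition of unity. The result $\rho_1$ satisfies
$$|\rho_1-\rho_0|\le Cd\,\varpi(d),\qquad|\partial(\rho_1-\rho_0)|\le C\varpi(d),\qquad|\partial^2\rho_1|\le C\varpi(d)/d .$$
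The Christoffel symbols are bounded and $\varpi(r)/r$ is nonincreasing, so $\rho_1$ has the required properties near $\partial\Omega$.

Modify $\rho_1$ on a compact subset of $\Omega$ to obtain a positive Morse function. As in [FI], move its finitely many critical points into $B_0$ by a compactly supported diffeomorphism of $\Omega$. Finally multiply by a small constant. ∎

For a constant $\Lambda$ fixed below and $\tau\geq1$, define on $[1/\tau,1]$
$$\gamma(r)=\Lambda\frac{\varpi(r)}r+\frac1{\tau r^2},\qquad \Phi'(r)=\tau\exp\int_{1/\tau}^r\gamma,\qquad\Phi(1/\tau)=1 .$$
Concavity of $\varpi$ gives $c\le\gamma\le C/r$ and $|\gamma'|\le2\gamma/r$ almost everywhere. With $\tau_*=\tau e^{\Lambda I(\tau)}$, we have
$$\tau r\le\Phi(r)\le C\tau_*,\qquad \Phi(r)\le C_L\ \text{ if }\tau r\le3L .\tag{1}$$
Below, $\Phi$ stands for $\Phi(\rho(x))$.

### 3.2. A Carleman estimate without loss

The usual Carleman estimate gains $\tau^{3/2}$. The next one gains the full factor $\tau^2$, at the price of a smaller weight on the left. It also allows an operator-valued potential of size $\tau^2$.

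**Lemma 6.** *There are $\Lambda,L,\varepsilon,C>0$ with the following property. Let $\tau\ge L$, and let $S$ be an operator on a Hilbert space $\mathcal H$ with*
$$\|S\|\le\varepsilon\tau^2,\qquad SS^*-S^*S\le\varepsilon^2\tau^3 .\tag{2}$$
*Let $1\le b\le m+1$, and let $W\in H^2(\Omega;\mathcal H)$ have compact support in $\{\tau\rho>L\}\setminus\overline{B_0}$. Then*
$$\tau^2\|e^{(b-1)\Phi}W\|\le C\|e^{b\Phi}(\Delta+S)W\| .$$

*Proof.* Put $\varphi=b\Phi(\rho)$, $X=\nabla\varphi$ and
$$\kappa=b\Phi''(\rho)|\nabla\rho|^2=\gamma(\rho)|X||\nabla\rho| .$$
In the region under consideration, $|X|\ge c\tau$ and
$$\operatorname{Hess}\varphi=\kappa\,\frac{X\otimes X}{|X|^2}+b\Phi'(\rho)\operatorname{Hess}\rho .$$
Fix $\Lambda$ so large that the last term has operator norm at most $\kappa/(100n)$. Then $a:=2\kappa-\Delta\varphi$ lies in $[0.99\kappa,1.01\kappa]$.

We have $\kappa\le C|X|/\rho$, $|\nabla\kappa|\le C\kappa/\rho$ and $1/\rho\le C|X|/L$. Fix $L$ so large that
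$$\kappa\le|X|^2/10,\qquad|\nabla\kappa|\le\kappa|X|/4 .\tag{3}$$
The two terms of $\gamma$ give, respectively,
$$\kappa|X|^2\ge c\tau^3,\qquad \kappa|X|^2\ge c\tau^4(\tau\rho)^{-2}\ge c\tau^4e^{-2\Phi}.\tag{4}$$

Let $w=e^\varphi W$, which by density we may take smooth. Write $S=R+iJ$ with $R,J$ self-adjoint. Regarding $X$ as a derivation,
$$e^\varphi(\Delta+S)W=P_1w+P_2w+aw,$$
where
$$P_1=\Delta+|X|^2+R,\qquad P_2=-2X-2\kappa+iJ .$$
Integration by parts gives the following identities, which involve only first derivatives of the metric:
$$\begin{aligned}
2\operatorname{Re}(\Delta w,-2Xw)&=\int4\operatorname{Hess}\varphi(\nabla w,\nabla w)-2\Delta\varphi\,|\nabla w|^2,\\
2\operatorname{Re}((|X|^2+R)w,-2Xw)&=\int4\operatorname{Hess}\varphi(X,X)|w|^2+2\Delta\varphi\,\langle(|X|^2+R)w,w\rangle,\\
2\operatorname{Re}(P_1w,-2\kappa w)&=\int4\kappa\big(|\nabla w|^2-\langle(|X|^2+R)w,w\rangle\big)+4\operatorname{Re}\langle\nabla\kappa\cdot\nabla w,w\rangle,\\
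2\operatorname{Re}(P_1w,iJw)&=\tfrac12\int\langle(S^*S-SS^*)w,w\rangle .
\end{aligned}$$
Add them. The terms containing $\Delta\varphi$ or an undifferentiated $\kappa$ combine to $2a\big(|\nabla w|^2-\langle(|X|^2+R)w,w\rangle\big)$. By (2) and (3),
$$2\operatorname{Re}(P_1w,P_2w)\ge\int(1.94-0.5)\,\kappa\big(|\nabla w|^2+|X|^2|w|^2\big)-\big(2.02\,\varepsilon\kappa\tau^2+\tfrac12\varepsilon^2\tau^3\big)|w|^2 .$$
For small $\varepsilon$, the bounds $|X|\ge c\tau$ and (4) show that this is at least $\int\kappa|X|^2|w|^2$.

On the other hand,
$$2\operatorname{Re}(P_1w,P_2w)\le\|P_1w+P_2w\|^2\le2\|e^\varphi(\Delta+S)W\|^2+2\|aw\|^2 ,$$
and $2a^2\le\kappa|X|^2/2$ by (3). Absorb the last term and use the second bound in (4). ∎

### 3.3. An interior estimate

Write $\nabla^{(2j)}=\Delta^j$ and $\nabla^{(2j+1)}=\nabla\Delta^j$.

**Lemma 7.** *Let $F,\dots,\Delta^{m-1}F\in H^2_{\rm loc}(\Omega;\mathcal H)$. Let $0\le\chi\le1$ be Lipschitz with compact support in $\Omega$ and $|\nabla\chi|\le C\tau$. Put*
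$$N_0=\|F\|_{L^2(\operatorname{supp}\chi)},\qquad N_k=\tau^{-k}\|\chi^k\nabla^{(k)}F\|\quad(1\le k\le 2m).$$
*Then $N_k\le C(N_0+N_{2m})$.*

*Proof.* For $0<k<2m$, one integration by parts gives $N_k^2\le N_{k-1}(N_{k+1}+CN_k)$. Hence $N_k\le sN_{k+1}+C_sN_{k-1}$ for every $s>0$. Induction on $k$ gives $N_k\le sN_{k+1}+C_sN_0$ for every $s>0$. Now descend from $k=2m-1$. ∎

### 3.4. Encoding the powers of $A$

Let $\tau=K\mu$, where the large constant $K$ is fixed at the end of this subsection. In particular we require $\varepsilon\tau^2\ge2\mu^2$. Until $K$ is fixed, constants do not depend on it.

On $\mathcal H=\ell^2(\mathbb N_0)$ define the weighted shift
$$(Sw)_k=s_{k+1}w_{k+1},\qquad s_k=\varepsilon\tau^2\min\{1,\sqrt{k/\tau}\}.$$
The operator $SS^*-S^*S$ is diagonal with entries $s_{k+1}^2-s_k^2\le\varepsilon^2\tau^3$. Hence $\zeta S$ satisfies (2) whenever $|\zeta|=1$.

Put $\pi_k=s_1\cdots s_k$ and $\pi_0=1$. Since $l!/\tau^l\ge e^{-\tau}$ for every $l$,
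$$\pi_k\ge e^{-\tau/2}(\varepsilon\tau^2)^k .\tag{5}$$
Define $F:\Omega\to\mathcal H$ by
$$F_{mj}=A^jf/\pi_{mj},\qquad F_k=0\ \text{ if }m\nmid k .$$
The Bernstein inequality and (5) give
$$\|F_k\|\le e^{\tau/2}2^{-k}.\tag{6}$$
Thus $F\in L^2(\Omega;\mathcal H)$ and $\|F\|\ge\|f\|=1$. By Lemma 7 and the local $H^2$ estimate, applied to each component, $\Delta^jF\in H^2_{\rm loc}$ for $j<m$. By construction,
$$(-\Delta)^mF=S^mF .\tag{7}$$
Every component of $F$ lies in $E_\mu$, so $F$ itself satisfies the inequality in (H).

Let $\zeta_1,\dots,\zeta_m$ be the $m$-th roots of unity, and set $G_j=\prod_{i>j}(\Delta+\zeta_iS)F$. Then $G_m=F$ and $(\Delta+\zeta_jS)G_j=G_{j-1}$. By (7), $G_0=0$.

Take $\chi=\chi_1(\tau\rho/L)\chi_2$ with smooth cutoffs $\chi_1,\chi_2$. Here $\chi_1=0$ on $(-\infty,2]$ and $\chi_1=1$ on $[3,\infty)$, while $\chi_2=0$ near $\overline{B_0}$ and $\chi_2=1$ outside $B_1$. Then $|\nabla\chi|\le C\tau$ and $|\Delta\chi|\le C\tau^2$. Put
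$$Y_j=\tau^{2j-2m}\|e^{(m+1-j)\Phi}\chi G_j\| .$$
For $1\le j\le m$, Lemma 6 with $b=m+2-j$ and $W=\chi G_j$ gives
$$Y_j\le CY_{j-1}+C\tau^{2j-2m-2}\|e^{(m+1)\Phi}[\Delta,\chi]G_j\| .$$

The commutator is supported in the union of the layer $\{2L\le\tau\rho\le3L\}$ and $\overline{B_1}$. By (7), we have $N_{2m}\le CN_0$ in Lemma 7. Hence the $L^2$ norm of
$$\tau^{2j-2m}\big(|G_j|+\tau^{-1}|\nabla G_j|\big)$$
is at most $C\|F\|$ on the layer, and at most $C\|F\|_{L^2(B_2)}$ on $B_1$. By (1), $\Phi\le C$ on the layer. Therefore
$$Y_j\le CY_{j-1}+C\|F\|+e^{C\tau_*}\|F\|_{L^2(B_2)} .$$
Since $Y_0=0$ and $\Phi\ge\tau\rho$, we obtain
$$\|e^{\tau\rho}F\|_{L^2(\tau\rho>3L)}\le C\|F\|+e^{C\tau_*}\|F\|_{L^2(B_2)} .\tag{8}$$

On $\{d>\delta/\mu\}$ we have $\tau\rho>c\delta K$. For large $K$, (H) shows that the left side of (8) is at least $C_0^{-1}e^{c\delta K}\|F\|$. Fix $K$ so large that the term $C\|F\|$ can be absorbed. Then
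$$1\le\|F\|\le e^{C_1\tau_*}\|F\|_{L^2(B_2)} .\tag{9}$$

### 3.5. Passing to $\omega$

Apply Lemma 7 to $A^jf$, with $\mu$ in place of $\tau$ and a fixed cutoff. This gives $\|\Delta^kf\|_{L^2(B_4)}\le C\mu^{2k}$ for *every* $k\ge0$. Hence
$$u(x,t)=\sum_{k\ge0}\frac{t^{2k+1}}{(2k+1)!}(-\Delta)^kf(x)$$
is entire in $t$ with values in $L^2(B_4)$, and the series also converges locally in $H^2$. It solves $(\Delta+\partial_t^2)u=0$, with $u(\cdot,0)=0$ and $\partial_tu(\cdot,0)=f$. Interior estimates give $|\nabla u|\le e^{C\mu}$ on $B_3\times(-2,2)$.

By Chebyshev's inequality, $|\nabla u(x,0)|=|f(x)|\le C\eta$ on at least half of $\omega\cap B_0$. As in [BM], we apply (LM) to the real and imaginary parts of $u$. This gives
$$\|\partial_tu(\cdot,t)\|_{L^2(B_2)}\le e^{C\mu}\eta^\theta\qquad(-1\le t\le1).$$
The left side is at most $e^{C\mu}$ for complex $|t|\le3$, and its logarithm is subharmonic. By the two-constants theorem, the displayed bound holds for complex $|t|\le1$ with a smaller $\theta$. Cauchy's estimates now give
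$$\|\Delta^kf\|_{L^2(B_2)}\le(2k)!\,e^{C\mu}\eta^\theta .\tag{10}$$

By (6), there is $C_2$ such that the components with $k>C_2\tau_*$ contribute at most $\frac12e^{-C_1\tau_*}$ to $\|F\|_{L^2(B_2)}$. For $k\le C_2\tau_*$, (5) and (10) give
$$\|F_k\|_{L^2(B_2)}\le e^{C\tau}\Big(\frac{4k^2}{\varepsilon\tau^2}\Big)^k\eta^\theta\le e^{C\tau_*(1+I(\tau))}\eta^\theta .$$
Inserting these bounds in (9) yields
$$1\le\exp\big(C\tau e^{(\Lambda+1)I(\tau)}\big)\eta^\theta .$$
Finally, $I(\tau)\le I(\mu)+\varpi(1)\log K$, and $I(\mu)=o(\log\mu)$ because $\varpi(r)\to0$. Theorem 1 follows. ∎

## 4. Proof of Theorem 2

A general system need not admit a Carleman estimate like Lemma 6. We replace it by a maximum principle, based on a quantitative Holmgren lemma for thin slabs. Throughout this section, $p=Nq$.

### 4.1. The slab lemma

Write $\zeta=(y,z')\in\mathbb R\times\mathbb R^n$.

**Lemma 8.** *For every $K_0$ there are $\varepsilon_0,C>0$ with the following property. Let*
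$$0<\varepsilon\le\varepsilon_0,\qquad h\ge1/\varepsilon,\qquad\ell=h\varepsilon^{-p},\qquad R\ge\ell\varepsilon^{-p-1}.$$
*Let $Q=\sum_{|\nu|\le q}a_\nu(\zeta)D^\nu$ have $N\times N$ coefficients that are holomorphic and bounded by $K_0$ on the polydisc of radius $R$ about $0$. Assume that the principal symbol at $0$ has an inverse of norm at most $K_0$ on the real unit sphere. If*
$$Qv=0\quad\text{and}\quad|v|\le e^{-\varepsilon y^2/h}\qquad\text{on }\ \Pi=\{|y|<h,\ |z'|_\infty<\ell\},$$
*then $|v(0)|\le Ch^Ce^{-\varepsilon h/16}$.*

*Proof.* Put $k=\varepsilon h\geq1$, $G(z')=e^{-k|z'|^2/\ell^2}$ and $\mathcal E=h^{1/2}\ell^ne^{-k/8}$. Note that $k/\ell=\varepsilon^{p+1}$, $\ell/R\le\varepsilon^{p+1}$ and $h\le\ell\le h^{p+1}$.

Let $w=\chi v$, where $\chi$ is a rescaled fixed cutoff, equal to $1$ on $\frac12\Pi$ and supported in $\frac34\Pi$. For small $\varepsilon_0$, the operator $Q$ is uniformly elliptic on $\Pi$. Interior estimates on unit balls give $|D^\nu w|\le C_\nu e^{-\varepsilon y^2/h}$ for every $\nu$. Since $Qw$ vanishes on $\frac12\Pi$,
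$$|G\,Qw|\le Ce^{-k/4}.\tag{11}$$

*Step 1: a root-free line.* Fix $\xi\in\mathbb R^n$. Put $\lambda=1+|\xi|$, and let $Q_0$ be the full symbol of $Q$ at $0$. We claim that some $s\in[0,\varepsilon/8]$ satisfies
$$\|Q_0(\sigma+is,\xi)^{-1}\|\le C\varepsilon^{-p}(\lambda+|\sigma|)^{-q}\qquad(\sigma\in\mathbb R).\tag{12}$$
If $|\sigma|+|\xi|$ exceeds a fixed constant, this holds for every such $s$ by ellipticity. The polynomial $\det Q_0(\cdot,\xi)$ has degree $p$, and its leading coefficient is bounded away from zero. Choose $s$ at distance at least $\varepsilon/(20p)$ from the imaginary parts of its roots. Then $|\det Q_0(\sigma+is,\xi)|\ge c\varepsilon^p$, and Cramer's rule gives (12) in the remaining bounded range.

*Step 2: moments.* For $\phi\in C_c^\infty(\Pi;\mathbb C^N)$ and $\gamma\in\mathbb N_0^n$, define
$$M_\gamma\phi(y)=e^{sy}\int\Big(\frac{z'}{4\ell}\Big)^\gamma e^{-i\xi\cdot z'}G(z')\phi(y,z')\,dz',\qquad[\phi]=\sup_\gamma\|M_\gamma\phi\|_{L^2(\mathbb R)} .$$
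The seminorm $[\cdot]$ is finite, and $[Qw]\le C\mathcal E$ by (11).

Clearly $[y^jz'^\gamma\phi]\le(4\ell)^{j+|\gamma|}[\phi]$. Expanding $a_\nu$ in its Taylor series, we get
$$[(a_\nu-a_\nu(0))\phi]\le C\varepsilon^{p+1}[\phi].\tag{13}$$
Integration by parts gives
$$M_\gamma\big((D_{z'_l}-\xi_l)\phi\big)=i\,\frac{\gamma_l}{4\ell}M_{\gamma-e_l}\phi-i\,\frac{8k}\ell M_{\gamma+e_l}\phi .$$
If $\gamma_l\le k$, the first term has norm at most $(k/\ell)[\phi]$. If $\gamma_l>k$, its norm is at most
$$C\gamma_l4^{-\gamma_l}e^{k/8}h^{1/2}\ell^n\|\phi\|_\infty\le C\mathcal E\|\phi\|_\infty .$$
Hence
$$[(D_{z'_l}-\xi_l)\phi]\le9\varepsilon^{p+1}[\phi]+C\mathcal E\|\phi\|_\infty .\tag{14}$$

*Step 3: absorption.* Put $Y=\sum_{j=0}^q\lambda^{q-j}[D_y^jw]$. Iterating (14) gives, for $j+|\nu'|\le q$,
$$[D_y^j(D_{z'}^{\nu'}-\xi^{\nu'})w]\le C\varepsilon^{p+1}Y+C\lambda^q\mathcal E .$$
In particular, $[D^\nu w]\le CY+C\lambda^q\mathcal E$ for $|\nu|\le q$. Together with (13) and $[Qw]\le C\mathcal E$, this yields
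$$[Q_0(D_y,\xi)w]\le C\varepsilon^{p+1}Y+C\lambda^q\mathcal E .$$
Since $M_\gamma D_y=(D_y+is)M_\gamma$, Plancherel's theorem and (12) give
$$Y\le C\varepsilon^{-p}[Q_0(D_y,\xi)w]\le C\varepsilon Y+C\varepsilon^{-p}\lambda^q\mathcal E .$$
For small $\varepsilon_0$ we conclude that $Y\le C\varepsilon^{-p}\lambda^q\mathcal E$. The terms $j=0,1$ of $Y$ and the Sobolev embedding on $\mathbb R$ give
$$|M_0w(0)|\le Ch^C\lambda e^{-k/8}.$$

*Step 4: Fourier inversion.* The vector $M_0w(0)$ is the Fourier transform of $Gw(0,\cdot)$ at $\xi$. The derivatives of this function are uniformly bounded, so also $|M_0w(0)|\le C\ell^n\lambda^{-2n-3}$. The geometric mean of the two bounds is at most $Ch^Ce^{-k/16}\lambda^{-n-1}$. Integrate in $\xi$ and use $G(0)w(0)=v(0)$. ∎

### 4.2. The extension

Write $z=(x,t)\in\Omega\times\mathbb R$ and define
$$u(x,t)=\sum_{j\ge0}\frac{(it)^{qj}}{(qj)!}(iA)^jf(x).\tag{15}$$
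Then $D_t^qu=iAu$, so
$$\mathcal Lu=0,\qquad\mathcal L=P(x,D_x)+iD_t^q .$$
The operator $\mathcal L$ is elliptic, because the principal symbol of $P$ is Hermitian and invertible. The Bernstein inequality gives
$$u(\cdot,t)\in E_\mu,\qquad\|u(\cdot,t)\|\le e^{\mu|t|},\qquad\|u(\cdot,t)\|\ge\tfrac12\ \text{ for }|t|\le\tfrac1{3\mu}.\tag{16}$$

In this section, let $\rho\in C^{1,\alpha}(\mathbb R^n)$ be a defining function: $\Omega=\{\rho>0\}$, $\rho\le1$, and $\nabla\rho\ne0$ on $\partial\Omega$. For $\tau\ge6\mu$, put
$$\beta=\frac\alpha{2p+2},\qquad\Phi(r)=\tau r+\tau r^{1+\beta}-(\tau r)^{1-\beta}.$$
If $L$ is large, then on $[L/\tau,1]$
$$\tfrac12\tau r\le\Phi\le2\tau r,\qquad0<\Phi'\le3\tau,\qquad\Phi''\ge\frac{c\tau}r\big(r^\beta+(\tau r)^{-\beta}\big).\tag{17}$$
Let $Z=\{\tau\rho\ge L\}\times\mathbb R$ and $\langle t\rangle=(1+t^2)^{1/2}$. For $z_*\in Z$, set
$$\Psi(z)=\Phi(\rho(x))-\tau\langle t\rangle-(n+1)\log(1+\tau|z-z_*|).$$

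### 4.3. The maximum principle

**Lemma 9.** *There are $L,r_0>0$, independent of $\mu,\tau,f,z_*$, such that the maximum of $e^\Psi|u|$ over $Z$ is attained at a point where $\tau\rho\le2L$ or $\rho\ge r_0$.*

*Proof.* By (16) and interior estimates, $e^\Psi|u|\to0$ as $|t|\to\infty$. So the maximum is attained at some $z_0=(x_0,t_0)$, and we may assume it is positive. Suppose that $r=\rho(x_0)$ satisfies $2L/\tau<r<r_0$. For small $r_0$ we have $|\nabla\rho(x_0)|\ge c$.

Write $z=z_0+\tau^{-1}O\zeta$, where $O$ is orthogonal and sends the $y$-axis to the direction of $(\nabla\rho(x_0),0)$. Set
$$h=c_1\tau r,\qquad\varepsilon=c_2\big(r^\beta+(\tau r)^{-\beta}\big),\qquad\ell=h\varepsilon^{-p}.$$
Here $c_1=(4\sup_\Omega|\nabla\rho|)^{-1}$. By (17), we can fix $c_2>0$, independently of large $L$ and small $r_0$, so that
$$\Phi''\,|\nabla\rho(x_0)|^2\,\tau^{-2}\ge2\varepsilon/h\qquad\text{on }[r/2,3r/2].\tag{18}$$
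Taking $L$ large and $r_0$ small makes $\varepsilon$ as small and $h$ as large as we wish. Moreover,
$$\varepsilon h\ge c\sqrt h,\qquad r\le r^\alpha\le C\varepsilon^{2p+2}.$$
The second bound implies
$$(\ell/\tau)^{1+\alpha}\le Cr\varepsilon^2,\qquad\ell\varepsilon^{-p-1}\le C\varepsilon\tau .\tag{19}$$

On the box $\Pi$ of Lemma 8, (19) gives
$$\rho(x)=r+|\nabla\rho(x_0)|\,y/\tau+O(r\varepsilon^2)\in[r/2,3r/2].$$
In particular, the box lies in $Z$. The error in linearising $\tau\langle t\rangle$ on the box is $O(\ell^2/\tau)=O(\varepsilon^2h)$. The logarithmic term of $\Psi$ changes by at most $C\log h$. With (17) and (18), we obtain
$$\Psi(z)\ge\Psi(z_0)+b\cdot\zeta+\varepsilon y^2/h-C\varepsilon^2h-C\log h\qquad(\zeta\in\Pi)$$
for some real vector $b$ with $|b|\le C$.

Let $v(\zeta)=e^{b\cdot\zeta}u(z)/|u(z_0)|$. By maximality,
$$|v(0)|=1,\qquad|v|\le h^Ce^{C\varepsilon^2h}e^{-\varepsilon y^2/h}\ \text{ on }\Pi .$$
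The function $v$ is annihilated by $Q=\tau^{-q}e^{b\cdot\zeta}\mathcal Le^{-b\cdot\zeta}$. In the variable $\zeta$, this operator is uniformly elliptic, and its coefficients are holomorphic and uniformly bounded on a polydisc of radius $c\tau$. By (19), Lemma 8 applies and gives
$$1\le Ch^C\exp\big(C\varepsilon^2h-\varepsilon h/16\big).$$
Since $\varepsilon h\ge c\sqrt h$, this is false when $L$ is large and $r_0$ is small. ∎

### 4.4. Absorbing the boundary layer

We may take $L$ so large that $B(z,1/\tau)\subset\Omega\times\mathbb R$ for all $z\in Z$. Put
$$U=e^{-\tau\langle t\rangle}u,\qquad J=\sup_{\{\rho\ge r_0\}\times\mathbb R}(1+|t|)|U| .$$
Compare the value of $e^\Psi|u|$ at $z_*=(x_*,t_*)$ with its maximum. Lemma 9 and (17) give
$$e^{\tau\rho(x_*)/2}|U(z_*)|\le e^{4L}\sup_{z\in Z}\frac{|U(z)|}{(1+\tau|z-z_*|)^{n+1}}+\frac{e^{2\tau}J}{1+|t_*|}.\tag{20}$$
For $z\in Z$ we have the interior estimate $|u(z)|^2\le C\tau^{n+1}\int_{B(z,1/\tau)}|u|^2$. So the square of the supremum in (20) is at most
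$$C\tau^{n+1}\int_{\Omega\times\mathbb R}\frac{|U(z)|^2}{(1+\tau|z-z_*|)^{2n+2}}\,dz .$$
Squaring (20) and integrating over $z_*\in Z$, we obtain
$$\|e^{\tau\rho/2}U\|_{L^2(Z)}\le C\|U\|_{L^2(\Omega\times\mathbb R)}+Ce^{2\tau}J .$$

Take $\tau=K\mu$ and apply (H) to $u(\cdot,t)$ for each $t$. For large $K$, the left side is at least $C_0^{-1}e^{c\delta K}\|U\|$. Fix $K$ so large that the term $C\|U\|$ can be absorbed. By (16), $\|U\|\ge c\mu^{-1/2}e^{-2\tau}$. Hence $J\ge e^{-C_1\tau}$.

On $\{\rho\ge r_0\}\times\mathbb R$, (16) and interior estimates give $|u|\le Ce^{\mu(|t|+1)}$. Since $\tau\ge6\mu$, this implies $(1+|t|)|U|\le Ce^{-\tau|t|/2}$ there for $|t|\ge1$. This is less than $e^{-C_1\tau}/2$ for $|t|\ge T_0$, where $T_0$ is a fixed constant. Therefore
$$\sup_{\mathcal K}|u|\ge e^{-C\mu},\qquad\mathcal K=\{\rho\ge r_0\}\times[-T_0,T_0].\tag{21}$$

### 4.5. Passing to $\omega$

Fix a ball $B\Subset\Omega$, with centre $x_B$, such that $|\omega\cap B|>0$. By interior analyticity and (16), $u$ extends holomorphically to a fixed connected complex neighbourhood of $\mathcal K\cup(\overline B\times\{0\})$, on which $|u|\le e^{C\mu}$.

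Applying (V) to $f=u(\cdot,0)$ gives $|f|\le e^{C\mu}\eta^\theta$ on a fixed complex ball about $x_B$. Cauchy's estimates on $j$ nested balls then give
$$|P^jf|\le C^j(qj)!\,e^{C\mu}\eta^\theta$$
on the ball of half the radius. By (15), $|u|\le e^{C\mu}\eta^\theta$ on a fixed real neighbourhood of $(x_B,0)$.

A second application of (V), now in $n+1$ variables, gives $\sup_{\mathcal K}|u|\le e^{C\mu}\eta^\theta$. Comparing with (21), we find $\eta\ge e^{-C\mu}$. This proves Theorem 2. ∎
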